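\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\one{{\mathbf 1}}
\def\sgn{{\mathrm{sgn}}}
\def\red{{\mathrm{red}}}

\begin{document}

\title[Lens space realization in a homology sphere]{The lens space realization problem in an arbitrary homology sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Berge's list governs the integer lens space surgeries in every homology sphere $Y$. Apart from finitely many quadratic families, a knot in a lens space with an integer surgery to $Y$ is homologous to a Berge knot. The coefficients of these families are bounded by a cubic polynomial in the dimension of the reduced Floer homology of $Y$, and no finite collection of families serves for all $Y$. The proof turns the surgery formula into a statement about the lattice points in a rectangle.
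\end{abstract}

\maketitle

\section{Introduction}

How much does the list of lens space surgeries owe to the three-sphere? Greene proved that a knot in a lens space with an integer surgery to $S^3$ is homologous to one of the knots found by Berge \cite{Berge,Greene}. Berge's list consists of several families with two or more parameters, along with two sporadic families in which the order of the lens space is a quadratic polynomial in one parameter. Tange found further quadratic families in the Poincar\'e sphere, in $\Sigma(2,3,7)$, and in many other Brieskorn spheres \cite{Tange1,Tange2}. He asked whether other homology spheres have lists of the same kind \cite[Question 1.1]{Tange2}. Our purpose is to prove that only these two patterns occur, whatever the homology sphere and whatever the knot.

Suppose that integer surgery along $K \subset L(p,q)$ produces an integer homology sphere $Y$, with either orientation. Then $[K]$ is $k$ times the class of a core of a Heegaard solid torus, where $k$ is a unit modulo $p$ and $q \equiv \pm k^2$. We say that $Y$ {\em realizes} the {\em pair} $(p,k)$. We identify the pairs $(p,\pm k^{\pm1})$, which differ only in the choice of oriented core. Every pair is realized by some homology sphere. A pair has a {\em normal form} consisting of integers $k,l,n,\epsilon$ with
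\[ 1 \le l \le k \le p/2, \qquad kl = np+\epsilon, \qquad \epsilon=\pm1. \]
Thus $l$ is the least positive integer that represents the class. The pair of a Berge knot is a {\em Berge pair}.

\subsection{Results.}

\begin{thm}\label{t: main}
For every integer homology sphere $Y$ there is a finite set of quadratic polynomials in $\Q[x]$ with the following property. Every pair realized by $Y$ either is a Berge pair or satisfies $p=f(l)$ for some $f$ in the set. Moreover, $Y$ realizes only $O_Y(\sqrt P)$ non-Berge pairs with $p \le P$.
\end{thm}

For comparison, the number of all pairs with $p\le P$ has order $P^2$, and the number that come from torus knots in $S^3$ has order $P\log P$. The dependence on $Y$ is only through the number
\[ R = \dim HF_{\red}(Y;\Z/2), \]
which does not depend on the orientation of $Y$.

\begin{thm}\label{t: quantitative}
There is an absolute constant $C$ such that, if $Y$ realizes a non-Berge pair, then its normal form satisfies
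\begin{enumerate}
\item $p < (2R+2)\,l^2$;
\item $n \le C(R+1)$; and
\item $c_0\,p = c_1l^2+c_2l+c_3$ for some integers $c_i$ with $c_0c_1 \ne 0$ and $|c_i| \le C(R+1)^3$.
\end{enumerate}
\end{thm}

For instance, if the pair is not Berge and $l$ is comparable to $p$, then $R+1$ is at least a constant multiple of $p$. The linear dependence on $R$ in (1) is the correct one: Tange's examples in $\Sigma(2,3,6m+1)$, where $R=m$, have $p \approx ml^2$ \cite{Tange2}.

The next result shows that the exponent in Theorem \ref{t: main} is sharp, and that the set of polynomials must depend on $Y$.

\begin{thm}\label{t: families}
Suppose that positive integers satisfy $\alpha k-\beta l=1$, $kl=np+1$, and $\gcd(\alpha\beta,n)=1$. For $s \ge 0$, set
\[ k_s=k+\beta ns, \qquad l_s=l+\alpha ns, \qquad p_s=(k_sl_s-1)/n. \]
Then a single homology sphere realizes all of the pairs $(p_s,k_s)$. If $n\ge3$ and $\alpha,\beta\ge4$, then only finitely many of them are Berge pairs.
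\end{thm}

An example is $(p_s,k_s)=(60s^2+111s+51,\,15s+14)$, where $(\alpha,\beta,n)=(4,5,3)$. Lastly, Greene's conclusion about the Alexander polynomial persists up to a bounded error. We write $\Delta_K$ for the symmetrized Alexander polynomial of the exterior of $K$.

\begin{thm}\label{t: alexander}
Suppose that integer surgery along $K\subset L(p,q)$ produces $Y$, and let $B$ be the simple knot homologous to $K$. (For a Berge pair, $B$ is the Berge knot.) Then
\[ \Delta_K(t)-\Delta_B(t)=(t^{1/2}-t^{-1/2})(t^{p/2}-t^{-p/2})\,E(t), \]
where the coefficients of $E$ are integers whose absolute values sum to at most $2R+1$.
\end{thm}

\subsection{Berge pairs.}\label{ss: list}

We follow the tabulation in \cite[Section 6.2]{JRasmussen} and \cite{Greene}. A pair is a Berge pair if some positive integer $k$ representing its class, not necessarily the one in the normal form, satisfies one of the conditions below. Here $s=\pm1$.

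\smallskip
\begin{tabular}{ll}
{\bf I, II} & $p=ik\pm1$, \quad $\gcd(i,k)\in\{1,2\}$;\\
{\bf III} & $p\equiv\pm d(2k-s) \pmod{k^2}$, \quad $d \mid k+s$, \quad $(k+s)/d$ odd;\\
{\bf IV} & $p\equiv\pm d(k+s) \pmod{k^2}$, \quad $d \mid 2k-s$;\\
{\bf V} & $p\equiv\pm d(k+s) \pmod{k^2}$, \quad $d \mid k+s$, \quad $d$ odd;\\
{\bf VII, VIII} & $k^2\pm k\pm1\equiv0 \pmod p$;\\
{\bf IX, X} & $11p=2k^2+sk+1$.
\end{tabular}

\subsection{Overview and organization.}

Greene's method combines Donaldson's theorem with the monotonicity of the correction terms. For a general $Y$ we know neither the intersection form nor monotonicity, so we argue differently.

In Section \ref{s: topology} we attach to a pair a function $a$ on $\Z/p$, whose values are the Alexander gradings of the simple knot. We show that $|a|\le p$ at all but $2R$ points. In Section \ref{s: crossings} we find that each lattice point in an $l\times k$ rectangle makes $a$ vary by $2p-k-l$. There are about $n$ such points, and the bound on $a$ confines nearly all of them to a short window in $\Z/p$. The main task is to show that this forces a Berge pair once $n$ is much larger than $R$. Section \ref{s: small} does so when $l$ is small compared with $p$, and Section \ref{s: large} does so when it is not. The Berge types, including their parity conditions, come out of the analysis directly. Section \ref{s: completion} deduces the Theorems.

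\subsection{Related work, and what remains.}

Caudell extended Greene's method to the Poincar\'e sphere \cite{Caudell}, and J. Rasmussen formulated the corresponding classification for L-space homology spheres \cite[Conjecture 1]{JRasmussen}. These concern the case $R=0$, for which versions of Theorem \ref{t: alexander} appear in \cite{Caudell,JRasmussen}. We use one earlier classification, due to S. Rasmussen, and only to prove Theorem \ref{t: quantitative}(1). It is stated as Theorem \ref{t: sarah} below.

We obtain $C$ by a compactness argument and do not compute it. Nor do we list the quadratic families of a given $Y$. In particular, for $S^3$ and the Poincar\'e sphere, the identification of those families remains the work of Greene and Caudell.

\section{Topological preliminaries}\label{s: topology}

Suppose that integer surgery along $K\subset L(p,q)$ produces $Y$. In this section and in Subsection \ref{ss: rectangle}, we allow any representatives $0<k,l<p$ of the pair with $kl=np+\epsilon$.

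The exterior of $K$ has first homology $\Z$. Identify its relative spin$^c$ structures with $\Z+(p-1)/2$ so that the meridian of $K$ acts by adding $p$, and so that the numbers $\chi_\xi=\chi(\widehat{HFK}(K,\xi))$ satisfy
\begin{equation}\label{e: chi}
\sum_\xi\chi_\xi t^\xi=\Delta_K(t)\,\frac{t^{p/2}-t^{-p/2}}{t^{1/2}-t^{-1/2}}
\end{equation}
\cite[Proposition 3.1]{JRasmussen}. The $\chi_\xi$ sum to $1$ over each class modulo $p$. Set
\[ A(\xi)=\sum_{m\in\Z}(\xi+mp)\,\chi_{\xi+mp}. \]
Then $A$ has period $p$, $A(\xi)\equiv\xi\pmod p$, and $A(-\xi)=-A(\xi)$. Define subsets of $\Z/p$ by
\[ W_k=\{ly : 0\le y<k\}, \qquad W_l=\{kx : 0\le x<l\}. \]
For a simple knot, the recursion in the next Lemma is the usual one for its Alexander gradings \cite{JRasmussen}.

\begin{lem}\label{l: a}
There is a $\xi_1$ for which the function $a(r)=A(r+\xi_1)$ on $\Z/p$ satisfies
\begin{enumerate}
\item $a(r)-a(r-k)=k-p\,\one[r\in W_k]$ and $a(r)-a(r-l)=l-p\,\one[r\in W_l]$;
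\item $a(\epsilon-k-l-r)=-a(r)$.
\end{enumerate}
In particular, $a$ and $A$ are the same for all knots that realize the pair.
\end{lem}

\begin{proof}
The Reidemeister torsion of the lens space shows that $(1-t^k)(1-t^l)\Delta_K(t)$ equals $(1-t)^2$ in $\Z[t]/(t^p-1)$, up to a factor $\pm t^j$ \cite{KY,Turaev}. Also, $1-t$ equals $1-t^{kl}$ up to such a factor. Differentiate \eqref{e: chi} and evaluate at a $p^{th}$ root of unity $\zeta\ne1$. For a suitable $\xi_1$, and a sign independent of $\zeta$, we obtain
\[ \sum_{r\in\Z/p}a(r)\zeta^r=\mp\,p\,\frac{1-\zeta^{kl}}{(1-\zeta^k)(1-\zeta^l)}. \]
Multiplying by $1-\zeta^k$ gives $a(r)-a(r-k)=\pm(k-p\,\one[r\in W_k])$, and similarly for $l$. The left side is $k$ modulo $p$, so the sign is $+$ if $p>2$. If $p=2$, then we arrange this by changing $\xi_1$. This proves (1).

We have $a(c-r)=-a(r)$ for $c=-2\xi_1$. Hence $W_k$ is invariant under $r\mapsto c+k-r$, which forces $c+k\equiv l(k-1)$. This proves (2). Finally, (1) and (2) determine $a$, and $A(\xi)$ is the unique value of $a$ congruent to $\xi$.
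\end{proof}

Call $r\in\Z/p$ {\em large} if $|a(r)|>p$.

\begin{prop}\label{p: floer}
At most $2R$ residues are large, and $|a(r)|\le p+Rl$ for all $r$.
\end{prop}

\begin{proof}
We use the surgery formula of Ozsv\'ath--Szab\'o \cite[Theorem 6.1]{OS}. The count of the reduced homology follows the one for knots in $S^3$ in \cite{NW2,Gainullin}; compare also \cite{NW1}. After mirroring if necessary, the surgery framing acts on relative spin$^c$ structures by adding $1$. Let $C_\xi=CFK^\infty(K,\xi)$, $\A_\xi=C_\xi\{\max(i,j)\ge0\}$, and $\B_\xi=C_\xi\{i\ge0\}$. The formula states that $HF^+(\pm Y)$ is the homology of the mapping cone of the sum of the projections
\[ v_\xi:\A_\xi\to\B_\xi, \qquad h_\xi:\A_\xi\to C_\xi\{j\ge0\}\simeq\B_{\xi+1}. \]
As usual, we truncate the cone to the $\A_\xi$ with $|\xi|\le b$ and the $\B_\xi$ with $-b<\xi\le b$, where $b\gg0$.

Since a lens space is an L-space, $H_*(\B_\xi)$ is a single tower. The group $H_*(\A_\xi)$ contains one tower, with finite-dimensional quotient $\A^\red_\xi$. On the towers, $v_\xi$ and $h_\xi$ act as $U^{V_\xi}$ and $U^{H_\xi}$, where $V_\xi,H_\xi\ge0$. The kernels of the two projections are $C_\xi\{i<0\le j\}$ and $C_\xi\{j<0\le i\}$. Taking Euler characteristics gives
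\begin{equation}\label{e: V}
V_\xi+\chi(\A_\xi^\red)=\sum_{m>0}m\,\chi_{\xi+mp}, \qquad H_\xi+\chi(\A_\xi^\red)=\sum_{m>0}m\,\chi_{\xi-mp}.
\end{equation}
Therefore $V_\xi-H_\xi=(A(\xi)-\xi)/p$.

The map on homology in the cone is already surjective on the towers. Thus $HF^+(\pm Y)$ is its kernel, and this is an extension of $\bigoplus\A_\xi^\red$ by the module of sequences $(x_\xi)$ of tower elements with $U^{H_{\xi-1}}x_{\xi-1}=U^{V_\xi}x_\xi$. That module contains the tower of $HF^+(\pm Y)$. Choose $\xi_0$ so that the bottom element of this tower has $x_{\xi_0}\ne0$. Projection to the coordinate $x_{\xi_0}$ is then an isomorphism on the tower. Counting the sequences with $x_{\xi_0}=0$ yields
\begin{equation}\label{e: R}
R=\sum_\xi\dim\A_\xi^\red+\sum_{\xi>\xi_0}V_\xi+\sum_{\xi<\xi_0}H_\xi.
\end{equation}

Let $D=\{\xi>0 : A(\xi)>\xi\}$. For $\xi\in D$ we have $V_\xi\ge1$ and $H_{-\xi}\ge1$. Hence $|D|\le R$, whatever the sign of $\xi_0$. Each value $a(r)>p$ gives an element $a(r)-p$ of $D$, and the first assertion follows by symmetry. By Lemma \ref{l: a}, the inequality $A(\xi)>\xi$ implies $A(\xi-l)>\xi-l$. Thus a value $a(r)>p+Rl$ would give $R+1$ elements $a(r)-p-il$ of $D$, where $0\le i\le R$. The second assertion follows, again by symmetry.
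\end{proof}

\section{Crossings}\label{s: crossings}

\subsection{Lattice points in a rectangle.}\label{ss: rectangle}

Let
\[ \Lambda=\{(x,y)\in\Z^2 : kx\equiv ly \pmod p\}. \]
The {\em height} of $(x,y)\in\Lambda$ is the integer $h=(kx-ly)/p$. Since $np\equiv-\epsilon\pmod l$, we have $\gcd(n,l)=1$ and
\begin{equation}\label{e: height}
h\equiv-\epsilon k\cdot nx\pmod l.
\end{equation}

\begin{defin}
A {\em crossing} is a point of $\Lambda$ with $0<x<l$ and $0<y<k$. Let $I$ denote the number of crossings, and let $\delta\in\{0,1\}$ have the parity of $1+n-I$. The {\em position} of a crossing is the representative $j\in(-l/2,l/2]$ of $nx+\delta l/2$ modulo $l$.
\end{defin}

The crossings are symmetric about the center of the rectangle, and their heights satisfy $|h|<n$. Distinct crossings have distinct values of $x$, of $y$, and of $j$.

\begin{lem}\label{l: crossings}
The following hold.
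\begin{enumerate}
\item $|n-I|\le1+(k+(2R+1)l+1)/p$.
\item For each crossing there is a number $m\equiv kx-\epsilon/2+\delta p/2\pmod p$ with $|m|\le(k+l)/2+Rl$.
\item All but at most $2R$ crossings have $|m|\le(k+l)/2$. We call these {\em good}. A good crossing satisfies
\[ |j|\le\frac{l(k+l+1)}{2p}. \]
\end{enumerate}
\end{lem}

\begin{proof}
Take $l$ steps of size $k$, starting from $0$. The step that ends at $kx$ lands in $W_k$ exactly when $x$ is the first coordinate of a crossing. Hence $a(\epsilon)-a(0)=kl-pI$. Next, $\epsilon\notin W_k$ and $\epsilon-k\in W_l$, so Lemma \ref{l: a} gives
\[ a(\epsilon)+a(0)=a(\epsilon)-a(\epsilon-k-l)=k+l-p. \]
Consequently
\begin{equation}\label{e: a0}
2a(0)=k+l-\epsilon-p(1+n-I), \qquad 2a(\epsilon)=k+l+\epsilon-p(1+I-n).
\end{equation}
Now (1) follows from Proposition \ref{p: floer}.

Given a crossing, put $r=kx=ly\in\Z/p$. Then $r\in W_k$ and $r-k\in W_l$, so there is a number $m$ with
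\[ a(r)=m-p+(k+l)/2, \qquad a(r-k-l)=m+p-(k+l)/2. \]
The congruence for $m$ follows from \eqref{e: a0} and $a(r)\equiv a(0)+r$. The bounds on $m$ follow from Proposition \ref{p: floer}, since at most $R$ values of $a$ exceed $p$ and at most $R$ lie below $-p$. Lastly,
\[ \frac mp\equiv\frac jl+\frac\epsilon p\Big(\frac xl-\frac12\Big)\pmod1, \]
so $|m|\ge|j|p/l-1/2$.
\end{proof}

\subsection{Large $p/l^2$.}

The following is the classification proved in S. Rasmussen's thesis, where the values $l\le100$ are checked by computer.

\begin{thm}[{\cite[Theorem 1.2 and the preceding discussion]{SRasmussen}}]\label{t: sarah}
Suppose that $p>l^2$. If the highest and lowest exponents of the polynomial \eqref{e: chi} for the simple knot of class $l$ in $L(p,\pm l^2)$ differ by less than $2p$, then $(p,l)$ is a Berge pair of one of the types I--V.
\end{thm}

\begin{prop}\label{p: twisting}
If $p\ge(2R+2)l^2$, then the pair is a Berge pair.
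\end{prop}

\begin{proof}
We may assume that $l\ge2$. Let $a_{\max}=a(r-l)$ be the largest value of $a$. Then $r\in W_l$, say $r=kx$ with $0\le x<l$. By \eqref{e: a0},
\[ 2a_{\max}\equiv k(2x+1)-l-\epsilon\pmod p. \]
Substituting $k=(np+\epsilon)/l$ gives $2a_{\max}=Jp/l-l+\vartheta$, where $J\in\Z$ and $|\vartheta|<1$. If $J>2l$, then $2a_{\max}>2p+p/l-2l\ge2p+2Rl$, contrary to Proposition \ref{p: floer}. Thus $J\le2l$ and $a_{\max}<p$. The simple knot has one generator in each spin$^c$ structure, so for it the polynomial \eqref{e: chi} is $\sum_rt^{a(r)}$. Now apply Theorem \ref{t: sarah}.
\end{proof}

\subsection{Large $n$.}\label{ss: limits}

Sections \ref{s: small} and \ref{s: large} prove the following result.

\begin{prop}\label{p: sequence}
Consider a sequence of pairs in normal form, each realized by some homology sphere, along which $n/(R+1)\to\infty$. Then the sequence contains a Berge pair.
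\end{prop}

Fix such a sequence. All asymptotic notation refers to it, and we pass to subsequences without comment. In particular, bounded real quantities converge and bounded integers are constant. We have $l\to\infty$ and $R=o(n)$. By Lemma \ref{l: crossings}, $I=n+o(n)$, and all but $o(n)$ crossings are good. Put
\[ \kappa=\lim k/p=\lim n/l, \qquad \lambda=\lim l/p. \]
The bound on the position of a good crossing becomes
\begin{equation}\label{e: window}
|j|\le\frac n2\Big(1+\frac lk\Big)+O(1).
\end{equation}

Write $\T=\mathbb R/\Z$, and $\|\cdot\|$ for the distance to $0$ in $\T$. Given a sequence of finite subgroups of $\T^d$, we may assume that each character eventually vanishes on all of them or on none. The characters of the first kind cut out a closed subgroup, the {\em limit group}. By Weyl's criterion, the finite subgroups equidistribute in it. Hence an open set that contains a vanishing proportion of their points is disjoint from the limit group. The same holds for cosets.

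We also need to compare the codings of two rotations.

\begin{lem}\label{l: codings}
Let $\ell\to\infty$, let $\rho,\sigma\in\T$, and let $J,J'\subset\T$ be arcs. Assume that $\sigma$ and the lengths of both arcs tend to $\kappa\in(0,1)$. If $\kappa=c/d$ in lowest terms, assume also that $\ell\|d\sigma\|$ is bounded away from $0$. Suppose that the words
\[ u_x=\one[x\rho\in J], \qquad u'_x=\one[x\sigma\in J'] \qquad (0\le x<\ell) \]
agree in all but $o(\ell)$ places. Then either
\begin{enumerate}
\item[(a)] $\ell\|\rho\mp\sigma\|\to0$ for one choice of sign; or
\item[(b)] $\kappa=c/d$, and there are real numbers $w\ne0$ and $e$, and an integer $c'$ prime to $d$, with
\[ \sigma=\frac cd+\frac{w+o(1)}{d\ell}, \qquad \rho=\frac{c'}d+\frac{e+o(1)}{d\ell}. \]
\end{enumerate}
\end{lem}

\begin{proof}
Call $\theta\in\T$ {\em slow} if $\ell\|i\theta\|$ is bounded for some $i\ge1$. A coding of a slow rotation consists of boundedly many periodic pieces. Each long piece either is constant or has least period equal to the order of $\lim\theta$. A coding of a rotation that is not slow has density $\kappa$ on every arithmetic progression of positive density. Thus $\rho$ is slow if and only if $\sigma$ is. If both are slow, then the hypothesis on $\ell\|d\sigma\|$ ensures that $u'$ has a long piece of least period $d$, and (b) follows.

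Suppose that neither is slow. The mean of $u'_x\exp(-2\pi\sqrt{-1}\,x\sigma)$ has modulus tending to $\sin(\pi\kappa)/\pi$. To compute the same mean for $u$, approximate the indicator function of $J$ by trigonometric polynomials. Only a frequency $i$ with $\ell\|i\rho-\sigma\|$ bounded contributes. There is at most one such $i$, and it is non-zero. Its contribution has modulus at most $|\sin(\pi i\kappa)|/(\pi|i|)$, and attains this bound, if non-zero, only when $\ell\|i\rho-\sigma\|\to0$. Since $|\sin(\pi i\kappa)|<|i|\sin(\pi\kappa)$ for $|i|\ge2$, we obtain (a).
\end{proof}

Consider case (b) with $e\ne0$. For some constant $\varphi$ and all but $o(\ell)$ values of $x$,
\[ u_x=1 \iff c'x+\lfloor ex/\ell+\varphi\rfloor\in\{0,\dots,c-1\}\pmod d. \]
Thus $u$ repeats a pattern of least period $d$, which is translated by $-\sgn(e)/c' \pmod d$ whenever the floor jumps. We call these values of $x/\ell\in(0,1)$ the {\em slips} of $u$. They are spaced $1/|e|$ apart. The same description applies to $u'$, with $(c,w)$ in place of $(c',e)$. The two words have the same slips and the same patterns.

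\section{Small classes}\label{s: small}

In this section we prove Proposition \ref{p: sequence} when $\lambda=0$. Note that either $\kappa=0$ or $l/k\to0$.

\subsection{The residue of $k$ modulo $l$.}

\begin{lem}\label{l: residue}
After possibly replacing $k$ by $p-k$ in case $\kappa=1/2$, we have $k=bl+t$ with $b\ge1$ and $|t|\le2$.
\end{lem}

\begin{proof}
(I) {\em Suppose that $\kappa=0$}, so that $n=o(l)$. By \eqref{e: height}, the points $(j,h)$ given by the good crossings lie in a translate of a lattice of covolume $l$. There are $n-o(n)$ of them, in a box of area $O(n^2)$. If they were not collinear, then their convex hull would have area at least $(n-o(n))\,l/2$, which is too big. So they lie on a line, whose direction is a primitive lattice vector $(j_1,h_1)$ with $j_1\ge1$.

The bounds $|h|<n$ and \eqref{e: window} give $|h_1|\le2$ and $j_1\le1+\lim l/k\le2$. Also $j_1k+\epsilon h_1\equiv0\pmod l$. If $j_1=1$, then we are done. If $j_1=2$, then $l/k\to1$, so $2(k-l)+\epsilon h_1$ is a multiple of $l$ of size $o(l)$. It vanishes, and $k-l\le1$.

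\smallskip

\noindent (II) {\em Suppose that $\kappa>0$.} Put $\rho=\epsilon k^2/p$ and $\sigma=k/p$, and observe that
\begin{equation}\label{e: lrho}
l\rho\equiv\sigma\pmod1.
\end{equation}
An integer $0<x<l$ is the first coordinate of a crossing exactly when $x\rho\in J=(0,k/p)$. For a good crossing, $x\sigma$ lies in a fixed arc $J'$ of length $(k+l)/p$. The points $x\sigma$ lie within $1/p$ of distinct multiples of $1/l$, so $J'$ contains $n+o(n)$ of them. Hence the two codings agree in all but $o(l)$ places. If $\kappa=c/d$, then $l\|d\sigma\|=|dn-cl|+o(1)$, and $dn\ne cl$ since $\gcd(n,l)=1$. Thus Lemma \ref{l: codings} applies with $\ell=l$.

Case (a) contradicts \eqref{e: lrho}, because $l\sigma\to0$ in $\T$. So (b) holds, with $c\le d/2$. Here $w=dn-cl$, and \eqref{e: lrho} shows that $e$ is an integer. We have
\begin{equation}\label{e: we}
cl\equiv-w, \qquad c'l\equiv c-e\pmod d.
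\end{equation}
Replacing $k$ by $p-k$ changes the signs of $\epsilon$, $\rho$, and $e$. We may therefore assume that $e\ge0$ if $d=2$.

Suppose that $e=0$. Then $\rho=c'/d+\vartheta/l$ and $\sigma=c/d+\vartheta$, where $0\ne\vartheta\to0$. An integer $0<x<l$ gives a crossing exactly when $c'x\in\{1,\dots,c-1\}$ modulo $d$, or when $c'x\in\{0,c\}$ and $\vartheta>0$. So $I/l\to(c\pm1)/d$, whereas $I/l\to\kappa$. Thus $e\ne0$. Since $J$ begins at $0$, the slips of $u$ are the points $i/|e|$ with $0<i<|e|$.

Suppose that $|e|\ge2$. Comparing slips shows that $|w|=|e|$, or else $|e|=2$ and $|w|=1$. Comparing the effect of a slip shows that $\sgn(e)c'\equiv\sgn(w)c\pmod d$. By \eqref{e: we},
\[ c\equiv\sgn(e)(|e|-|w|)\pmod d. \]
Hence $|e|=2$, $|w|=1$, and $c\equiv\sgn(e)$. Since $c\le d/2$, it follows that $(c,e)=(1,2)$.

Suppose that $|e|=1$. There are no slips, so $|w|=1$. Comparing patterns shows that a progression of $c$ terms with difference $c/c'$ fills $c$ consecutive residues modulo $d$. As $c\le d/2$, either $c=1$ or $c'\equiv\pm c$. If $c\ge2$, then $d\ge5$, and \eqref{e: we} gives $c\equiv e\mp w$. So $(c,e)=(2,1)$.

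In every case $|w|=1$ and $|c-e|\le2$. The vector $(d,\,p(d\rho-c'))$ belongs to $\Lambda$ and has height $c-e$. Since $nd\equiv w\pmod l$, equation \eqref{e: height} gives $k\equiv\pm(c-e)\pmod l$.
\end{proof}

\subsection{Producing the Berge types.}

Take $k=bl+t$ as in Lemma \ref{l: residue}. The conclusions of Subsection \ref{ss: limits} still hold for this $k$, and $n\le l/2+o(l)$. If $t=0$, then the diagonal of the rectangle contains $l-1$ crossings, contrary to $I=n+o(n)$. The next two Lemmas treat the other values.

\begin{lem}\label{l: one}
If $t=\pm1$, then the sequence contains a pair of type III, IV, VII, or VIII.
\end{lem}

\begin{proof}
If $b=1$, then $k=l+1$ and $k^2-k-\epsilon\equiv0\pmod p$, which is type VII or VIII. Assume that $b\ge2$. Put $\tau=\epsilon t$, and define $z$ modulo $n$ by $zl\equiv\tau$. Multiplying $bl^2+tl-\epsilon\equiv0\pmod n$ by $z^2$ gives
\begin{equation}\label{e: z}
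z(z-1)\equiv\epsilon b\pmod n.
\end{equation}
The points of $\Lambda$ of height $h$ are given by
\[ nx=il-\tau h, \qquad ny=(i-h)k-\tau bh, \qquad i\equiv zh\pmod n. \]
For $0<h<n$ we have $h<l$ and $bh<k$. So such a point is a crossing exactly when
\begin{equation}\label{e: criterion}
h<i\le n \quad (\tau=1), \qquad\qquad h\le i<n \quad (\tau=-1).
\end{equation}
No crossing has height $0$. Thus $I=2|\mathcal H|$, where $\mathcal H$ is the set of positive heights of crossings.

\smallskip

\noindent (a) {\em $n$ is odd.} Otherwise $\delta=1$, and a crossing of height $h>0$ has $|j|=|l/2-h|$. If $\kappa=0$, then no crossing is good. If $\kappa>0$, then $l/k\to0$, and the good ones have $h\ge n/2-o(n)$. Then $\mathcal H$ agrees with the interval $(n/2,n)$ up to $o(n)$ elements. However, \eqref{e: criterion} shows that $2h\in\mathcal H$ implies $h\in\mathcal H$, a contradiction.

\smallskip

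\noindent (b) {\em $z\equiv2$ or $-1\pmod n$.} By (a), $\delta=0$, so $|j|=\min(h,l-h)=h+o(n)$. Put $\theta=(1-\lim l/k)/2\ge1/4$. By \eqref{e: window}, only $o(n)$ elements of $\mathcal H$ exceed $(1-\theta)n$. Therefore the limit group of the points $(u,v)=(h/n,zh/n)\in\T^2$ misses the triangle $1-\theta<u<v<1$. Negating, it misses the triangle $0<v<u<\theta$.

So the limit group is proper. Since $n\to\infty$, it is defined by one equation $dv=eu$ with $d\ge1$, and $dz\equiv e\pmod n$. The line $dv=eu$ shows that $e\le0$ or $e\ge d$. If $e\ge d$, then the line $dv=eu-1$ enters the region $0<v<u$ at $u=1/e$. If $e\le0$, then the line $dv=eu+1$ enters it at $u=1/(d-e)$. Hence
\[ \max(e,d-e)\le1/\theta. \]

Suppose that $b\le3$. By \eqref{e: z}, $e(e-d)\equiv\epsilon bd^2\pmod n$, and this is an equality because both sides are bounded. So $e/d$ is a rational root of $X(X-1)=\epsilon b$, which forces $e/d\in\{2,-1\}$. Then $2d\le1/\theta\le4$. Since $n$ is odd, $z\equiv e/d$.

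Suppose that $b\ge4$. Then $1/\theta<3$, so $d\le2$ and $e/d\in\{-1,0,1,2\}$. Again $z\equiv e/d$. If $z\equiv0$ or $1$, then \eqref{e: criterion} holds for all $h$ or for none, contrary to $I=n+o(n)$. This proves (b).

\smallskip

By (b) and \eqref{e: z}, $n$ divides $b-2\epsilon$. Furthermore,
\[ np=(b-2\epsilon)l^2+\epsilon(2l-\tau)(l+\tau). \]
If $z\equiv2$, then $d=(2l-\tau)/n$ is an integer and $p\equiv\epsilon d(l+\tau)\pmod{l^2}$. This is type IV. If $z\equiv-1$, then $d=(l+\tau)/n$ is an integer and $p\equiv\epsilon d(2l-\tau)\pmod{l^2}$. By (a), this is type III.
\end{proof}

\begin{lem}\label{l: two}
If $t=\pm2$, then the sequence contains a pair of type V.
\end{lem}

\begin{proof}
Put $\tau=\epsilon t/2$. By \eqref{e: height}, $h\equiv-2\tau j\pmod l$. If $\kappa=0$, then $|h|+2|j|<l$ for every good crossing. If $\kappa>0$, then the same holds for all but $o(n)$ of them, by \eqref{e: window}. Thus $h=-2\tau j$, and in particular $|j|<n/2$, for all but $o(n)$ crossings. Call these crossings {\em regular}. They occupy all but $o(n)$ of the positions in $(-n/2,n/2)$, and their heights all have the same parity.

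Each position $j$ determines $x$ modulo $l$. Put $u=-\tau j/n$ and $X=x/l$. A regular crossing has $y/k=X-2u+o(1)$, so it satisfies $2u-o(1)<X<1$. Choose integers $d,i$ with $nd=il-\tau$. When $u$ increases by $1/n$, the value of $X$ increases by $d/l=i/n+O(1/(nl))$ modulo $1$. So the points $(u,X)$ equidistribute in a coset of the limit group of the subgroups generated by $(1/n,i/n)$.

Over $0<u<1/2$, this coset lies in the region $2u\le X\le1$, which narrows to a point as $u\to1/2$. The coset is therefore a single line $X=1+i(u-1/2)$, where we may take $i\in\{0,1,2\}$. The value $i=0$ is impossible, since $n>1$.

The vector $v=(d,(kd-2p)/l)$ is integral, because $n(kd-2p)\equiv2\epsilon-\tau t=0\pmod l$. It belongs to $\Lambda$ and has height $2$. With $o(n)$ exceptions, regular crossings in consecutive positions differ by $v$. If $v/2\in\Lambda$, then their midpoints give $n-o(n)$ further crossings, which is too many. So $v/2\notin\Lambda$.

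Suppose that $i=2$. Then $n/2-o(n)$ regular crossings are spread evenly along the bottom of the rectangle, with $y/k=o(1)$, and as many along the top. The vectors $v$ and $(l,k)$ span a sublattice of index $2$ in $\Lambda$, so $\Lambda$ contains $(l,k)/2$ or $((l,k)+v)/2$. Translating the left half of the bottom row by this vector gives $n/4-o(n)$ further crossings, which is again too many.

Hence $i=1$ and $nd=l-\tau$. If $d$ were even, then $l$ would be odd and $v/2$ would belong to $\Lambda$. So $d$ is odd. Finally,
\[ np=(b+\epsilon)l^2-\epsilon(l-\tau)^2. \]
Thus $n$ divides $b+\epsilon$, and $p\equiv-\epsilon d(l-\tau)\pmod{l^2}$. This is type V.
\end{proof}

\section{Large classes}\label{s: large}

We now prove Proposition \ref{p: sequence} when $\lambda>0$. Here $R=o(p)$, so only $o(p)$ residues are large. Call the sequence {\em rational} if a fixed non-zero multiple of $k$ is congruent modulo $p$ to a fixed integer. This condition is symmetric in $k$ and $l$. We treat rational sequences first, and may then assume that no subsequence is rational.

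\subsection{Rational sequences.}

\begin{lem}\label{l: rational}
A rational sequence contains a pair of type III, IV, or V.
\end{lem}

\begin{proof}
In this proof we choose $0<k,l<p$ with $kl\equiv1\pmod p$. We are free to exchange $k$ and $l$, and to replace both by their negatives. The limits $\kappa$ and $\lambda$ lie in $(0,1)$. They are rational, as are $\rho=\lim k^2/p$ and $\rho'=\lim l^2/p$ in $\T$. Let $g,N,M,M'$ denote the orders in $\T$ of $\kappa,\lambda,\rho,\rho'$, respectively. For $\theta\in\T$, set
\[ F_\theta(u)=\sum_{\nu=1}^u\big(\kappa-\one[\theta+\nu\rho\in(0,\kappa)]\big), \qquad G_\theta(v)=\sum_{\nu=1}^v\big(\lambda-\one[\theta+\nu\rho'\in(0,\lambda)]\big). \]

\smallskip

\noindent (I) {\em The two directions add.} A residue $r$ belongs to $W_k$ exactly when $kr\in[0,k)$ modulo $p$, and adding $l$ to $r$ changes $kr$ by only $1$. The same holds with $k$ and $l$ exchanged. So for $u,v$ in any fixed range, and for all but $o(p)$ residues $r$,
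\[ a(r+uk+vl)/p=a(r)/p+F_{kr/p}(u)+G_{lr/p}(v)+o(1), \]
and the left side lies in $[-1,1]$. In particular $F_\theta$ is bounded for generic $\theta$, which forces $g\mid M$. Hence $F_\theta$ has least period $M$, and it is independent of the generic value $\theta$, up to a shift and an additive constant. Let $\omega=\max F_\theta-\min F_\theta$. Likewise $N\mid M'$, and we define $\omega'$ from $G=G_\theta$. The numbers $a(r)/p$ equidistribute modulo $1$, whereas $\min F_\theta+\min G_{\theta'}$ takes finitely many values. Therefore
\begin{equation}\label{e: omega}
\omega+\omega'<2.
\end{equation}

\smallskip

\noindent (II) {\em Drops.} Write $\lambda=j/N$, put $j_0=\min(j,N-j)$, and choose $e$ with $e\rho'=1/M'$. Up to an overall sign, $G$ rises by $j_0/N$ at each step, except for $j_0M'/N$ {\em drops} in each period, where it falls by $1-j_0/N$. The times of the drops form a progression with difference $e$ modulo $M'$. Multiply the values of $G$ just before the drops by $N$. We obtain
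\begin{itemize}
\item[($*$)] $j_0M'/N$ integers that lie in an interval of length $N(\omega'-1)+j_0$ and form a progression modulo $N$ whose difference is the unit $\pm ej$.
\end{itemize}

Suppose that $\omega'<1$. Then the integer $G(v+N)-G(v)$ vanishes, so $M'=N$. The $N$ values of $G$ are distinct modulo $1$, so $\omega'=1-1/N$. The interval in ($*$) has length $j_0-1<N/2$. Hence the successive differences are equal as integers, and they equal $\pm1$ if $j_0>1$. In summary,
\begin{equation}\label{e: balanced}
\omega'<1\implies M'=N, \quad \omega'=1-1/N, \quad\text{and}\quad (j_0=1 \text{ or } \rho'=\pm\lambda).
\end{equation}
The same holds for $F$.

\smallskip

\noindent (III) {\em The form of $k$ and $l$.} By \eqref{e: omega}, we may assume that $\omega<1$. Then $M=g$ and $\omega'<1+1/g$. Write $\kappa=i/g$ and $gk=ip+z$. The integer $z$ is constant, since the sequence is rational. From $gk^2\equiv zk$ we get $z\kappa=g\rho=0$ in $\T$, so $g\mid z$, and then $g\mid p$. After negating $k$ and $l$ if necessary,
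\[ p=gP, \qquad k=iP+\alpha, \qquad \alpha l=jP+1, \]
where $\alpha\ge1$ is constant and $j\equiv-il\pmod g$. The integer $j$ is prime to both $\alpha$ and $g$. So $N=g\alpha$, and this $j$ agrees with the one in (II). From $Nl^2\equiv gl$ we see that $N\rho'=j/\alpha$ has order $\alpha$. Hence $M'=\alpha N$.

\smallskip

\noindent (IV) {\em Suppose that $\alpha=1$.} Then $\omega'\le1$. The $g$ values of $G$ are distinct modulo $1$, so in fact $\omega'<1$. We have $\rho=(k+1)\kappa$ and $\rho'=(l+1)\lambda$, so $k+1$ and $l+1$ are units modulo $g$. By \eqref{e: balanced}, modulo $g$,
\[ (i\equiv\pm1 \text{ or } k\equiv-2) \qquad\text{and}\qquad (j\equiv\pm1 \text{ or } l\equiv-2). \]
If $k\equiv l\equiv-2$, then $g=3$ and $j\equiv\pm1$. So by symmetry we may assume that $j\equiv\pm1$. Then $l_0=1\pm P$ represents $l$ modulo $p$, and $p=\pm g(l_0-1)$. If $k\equiv-2$, then $g\mid2l_0+1$, and $(p,|l_0|)$ has type IV. Otherwise $i\equiv\pm1$, so $l\equiv\pm1\pmod g$. As $l+1$ is a unit, $g$ is odd and divides $l_0-1$. Then $(p,|l_0|)$ has type V.

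\smallskip

\noindent (V) {\em Suppose that $\alpha\ge2$.} The $\alpha j_0$ integers in ($*$) lie in an interval of length at most $\alpha+j_0-1$. They take at most $\alpha+j_0<N$ values, so they are distinct and $\alpha j_0\le\alpha+j_0$. Since $\gcd(\alpha,j_0)=1$, we get $j_0=1$.

We now have $\alpha$ integers in an interval of length $\alpha\le N/2$. Their successive differences are congruent units modulo $N$, so they are equal, and their common value is $\pm1$. Thus $e\equiv\pm1\pmod N$.

One of $l$ and $p-l$ equals $l_0=(P+s)/\alpha$, where $s=\pm1$. So $p=g(\alpha l_0-s)$ and
\[ \rho'=\lim\frac{(P+s)^2}{\alpha^2gP}=\frac{\alpha l_0+s}{\alpha N}. \]
Hence $e$ is inverse to $\alpha l_0+s$ modulo $\alpha N$, and $\alpha l_0+s\equiv\pm s\pmod{g\alpha}$. The plus sign would make $g$ divide both $l_0$ and $p$. The minus sign gives $\alpha=2$ and $g\mid l_0+s$. If $(l_0+s)/g$ were even, then $e\equiv\pm1\pmod{M'}$. Two drops would then be consecutive, giving $\omega'\ge2-1/g\ge1+1/g$. So the quotient is odd, and $p=g(2l_0-s)$ has type III.
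\end{proof}

\subsection{The remaining sequences.}

Return to the normal form. Either $\kappa+\lambda<1$ or $\kappa=\lambda=1/2$.

\begin{lem}\label{l: generic}
If no subsequence is rational and $\kappa+\lambda<1$, then the sequence contains a pair of type VII or VIII.
\end{lem}

\begin{proof}
Consider the limit group of the points $(s,X,X')=(r,\epsilon lr,\epsilon kr)/p\in\T^3$. The crossings correspond to the points with $(X,X')$ in the rectangle $(0,l/p)\times(0,k/p)$, and they have density $\kappa\lambda>0$. By Lemma \ref{l: crossings}, the points of the limit group that lie over $\Pi=(0,\lambda)\times(0,\kappa)$ have $s$ in a closed arc of length $\kappa+\lambda$.

A character that vanishes on the limit group is a fixed relation
\[ \gamma+\epsilon\alpha l+\epsilon\beta k\equiv0\pmod p. \]
A non-zero relation has $\alpha\beta\ne0$, since the sequence is not rational. It follows that the relations form a group of rank at most one, and that the points over $\partial\Pi$ have measure zero. So the limit group has points over $\Pi$. If no relation had $\gamma\ne0$, then $s$ would be unconstrained over $\Pi$. Thus the relations are generated by one with $\alpha\beta\gamma\ne0$.

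The values of $s$ over $\Pi$ are then those for which $\gamma s$ lies in an open arc of length $|\alpha|\lambda+|\beta|\kappa$. They avoid an arc of length $1-\kappa-\lambda>0$, so
\[ 1-|\alpha|\lambda-|\beta|\kappa\ge|\gamma|(1-\kappa-\lambda). \]
Hence $|\alpha|=|\beta|=|\gamma|=1$. Multiplying the relation by $k$ gives $k^2\pm k\pm1\equiv0\pmod p$.
\end{proof}

\begin{lem}\label{l: half}
If no subsequence is rational and $\kappa=\lambda=1/2$, then the sequence contains a pair of type VII or VIII.
\end{lem}

\begin{proof}
Choose $0<k,l<p$ with $kl\equiv1\pmod p$. For $i=1,2$, write the least positive residues of $k^i$ and $l^i$ as $(p+K_i)/2$ and $(p+L_i)/2$. Then $K_1$ and $L_1$ are $o(p)$. Both tend to infinity in absolute value, since no subsequence is rational. Assume by symmetry that $|L_1|\le|K_1|$. As $K_1L_1\equiv4$, we have $|K_1L_1|\ge p-4$. Write residues as $r=ly$. Lemma \ref{l: a} gives
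\[ a(r)-a(r-2k)=K_1+p\,\Gamma(y), \qquad \Gamma(y)=1-\one[y\in[0,k)]-\one[y-k^2\in[0,k)], \]
with $y$ read modulo $p$.

\smallskip

\noindent (I) {\em There is an interval $\mathcal I$ of $\ell\ge|K_1|/2$ values of $y$ on which $\Gamma$ is a non-zero constant. For each $\eta>0$, all but $o(\ell)$ of its points satisfy}
\begin{equation}\label{e: tame}
|a(r)|,\ |a(r-2k)|\le(1+\eta)p.
\end{equation}

If $|K_2|/p$ has a positive limit, then $\Gamma=-1$ on an interval of length comparable to $p$, and the claim holds because $R=o(p)$.

Suppose that $K_2=o(p)$. Then $\Gamma$ is supported on two intervals, near $0$ and near $p/2$, of lengths $|K_1\pm K_2|/2$. Let $\mathcal I$ be the longer one, so that $\ell=(|K_1|+|K_2|)/2$. Adding $2k$ to $r$ adds $K_2\ne0$ to $y$. The values of $y$ within $p/8$ of $\mathcal I$ split into $|K_2|$ progressions with this difference. Along each, $a$ changes by $K_1$ per step outside $\mathcal I$, and it changes monotonically, by about $p$ per step, inside $\mathcal I$.

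If $\ell/|K_2|\to\infty$, then each progression has $|a|\ge p\ell/(3|K_2|)$ at one end of its passage through $\mathcal I$. It then contains at least a constant times $p/|K_2|$ large residues, contrary to $R=o(p)$. So each progression meets $\mathcal I$ boundedly often. If \eqref{e: tame} fails on a progression, then by monotonicity it fails at one end of the passage. That progression then contains at least a constant times $\eta p/\ell$ large residues. So there are $o(\ell)$ such progressions, and the claim follows.

\smallskip

\noindent (II) {\em Two codings agree on $\mathcal I$.} By (I), for all but $o(\ell)$ points of $\mathcal I$ the value $a(r)$ lies within $o(p)$ of a fixed interval, namely $[0,p]$ if $\Gamma=1$ and $[-p,0]$ if $\Gamma=-1$. Put $\sigma=l/p$. We have $a(r)/p\equiv y\sigma+\xi_1/p \pmod 1$ and $\ell\|2\sigma\|=\ell|L_1|/p\ge1/2-o(1)$. So only $o(\ell)$ of the values $a(r)$ come within $o(p)$ of an endpoint. Thus, with $o(\ell)$ exceptions, $a(r)$ is the representative of $r+\xi_1$ in the fixed interval.

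By Lemma \ref{l: a}, again with $o(\ell)$ exceptions, $r\in W_l$ exactly when $y\sigma$ lies in a certain arc of length $l/p$. By definition, $r\in W_l$ exactly when $y\rho\in[0,l/p)$, where $\rho=l^2/p$. Hence Lemma \ref{l: codings} applies.

\smallskip

\noindent (III) {\em Suppose that case (a) holds.} Then $l^2\equiv\pm l+b\pmod p$ with $b=o(p/\ell)$, so $bK_1=o(p)$. Multiplying by $2k$ gives $L_1\equiv\pm2+bK_1$, and this is an equality because both sides are $o(p)$. Since $|K_1|\ge|L_1|\to\infty$, we obtain $b=\pm1$. The pair has type VII or VIII.

\smallskip

\noindent (IV) {\em Suppose that case (a) fails.} Then (b) holds with $d=2$ and $|w|\ne|e|$, where
\[ |w|=\lim\ell|L_1|/p, \qquad |e|=\lim\ell|L_2|/p. \]
If one of these exceeded $2$, then its word would have two slips, and comparing the words would give $|w|=|e|$. (When $e=0$, the word $u$ changes at most once on each parity class.) So $|w|,|e|\le2$. In particular, $\ell$, $K_2$, and $L_2$ are $o(p)$, and $\ell=(|K_1|+|K_2|)/2$.

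We have $K_iL_j\equiv4k^il^j+p^2\pmod{2p}$. So there are integers $N_{ij}$, all of the parity of $p$, with
\begin{align*}
K_1L_1&=N_{11}p+4, & K_1L_2&=N_{12}p+2L_1,\\
K_2L_1&=N_{21}p+2K_1, & K_2L_2&=N_{22}p+4.
\end{align*}
Passing to the limit gives
\[ N_{11}N_{22}=N_{12}N_{21}, \qquad |N_{11}|+|N_{21}|=2|w|, \qquad |N_{12}|+|N_{22}|=2|e|. \]
We know that $N_{11}\ne0$. If $N_{22}=0$, then $K_2=L_2=\pm2$, so $N_{12}=0$ and $L_1=\pm K_1$. This gives $k^2\equiv\pm1$, contrary to $K_2=o(p)$. Thus all four entries are non-zero. The columns of the matrix $(|N_{ij}|)$ are proportional and unequal, and its entries have the same parity. So both entries of the larger column are at least $3$. This contradicts $|w|,|e|\le2$.
\end{proof}

This completes the proof of Proposition \ref{p: sequence}.

\section{Proofs of the main results}\label{s: completion}

\begin{proof}[Proof of Theorem \ref{t: quantitative}]
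Part (1) is Proposition \ref{p: twisting}. If (2) failed for every $C$, then a sequence of non-Berge pairs would violate Proposition \ref{p: sequence}.

For (3), put $S=R+1$. All implied constants below are absolute. By (1) and (2),
\[ l^2\le kl=O(Sp), \qquad k^2=O(S^2p^2/l^2)=O(S^3p). \]
Suppose first that $p\le k+(2R+1)l+1$. Then $p\le4Sl$, so $l=O(S^2)$. Write $p=l^2+c_2l+c_3$ with $0\le c_3<l$. Both $c_2$ and $c_3$ are $O(S^2)$, as required.

Otherwise, Lemma \ref{l: crossings} gives $|n-I|\le1$. Suppose that $I\le1$. The diagonal contains $\gcd(k,l)-1$ crossings, so $\gcd(k,l)\le2$. If $I=1$, then the crossing is the center of the rectangle, so $k$ and $l$ are even and $n$ is odd. In either case $n\le1$, and the pair has type I or II.

Thus there are two crossings. Let $(x,y)$ be their difference, let $h$ be its height, and let $\mu$ be the difference of their values of $m$. Then
\[ 0<|x|<l, \qquad 0<|y|<k, \qquad |h|\le2n, \qquad |\mu|\le k+(2R+1)l, \]
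and $\mu\equiv kx\equiv ly\pmod p$. Hence
\[ \mu k=\epsilon y+ip, \qquad \mu l=\epsilon x+jp \]
for integers $i=O(S^3)$ and $j=O(S^2)$. They are non-zero, since $k\nmid y$ and $l\nmid x$. Eliminating $\mu$ gives $il-jk=\epsilon h$. Multiplying by $l$ gives
\[ jn\,p=il^2-\epsilon hl-\epsilon j. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: main}]
The first assertion follows from Theorem \ref{t: quantitative}(3). A non-Berge pair with $p\le P$ has $l=O_Y(\sqrt P)$ by Theorem \ref{t: quantitative}(2), and each value of $l$ allows only boundedly many values of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: families}]
We use an annulus twist, as in Osoinach's construction \cite{Osoinach}. Attach solid tori $V_1$ and $V_2$ to the two ends of $(\mathbb R^2/\Lambda)\times[0,1]$, with meridians $(0,p)$ and $(p,0)$. The result is a lens space of order $p$. A curve $(x,y)\in\Lambda$ on a level torus has winding numbers $x$ in $V_1$ and $y$ in $V_2$. For a suitable orientation, its linking number with a curve $(x',y')$ on a level closer to $V_2$ is $xy'/p$.

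The vectors $u_1=(\alpha,k+\beta)$ and $u_2=(l-\alpha,-\beta)$ belong to $\Lambda$, and their intersection number is $\pm n$. They are primitive because $\gcd(\alpha\beta,n)=1$. Represent them by curves on different levels, with $u_1$ closer to $V_1$. Take a collar of each curve in its level, and join the collars by a band. We obtain a pair of pants bounded by $u_1$, $u_2$, and a knot $K$ homologous to $u_1+u_2=(l,k)$. In the framing given by the pants, $K$ has self-linking number
\[ \big(\alpha(k+\beta)-\beta(l-\alpha)-2\alpha\beta\big)/p=1/p. \]
So surgery along $K$ produces a homology sphere $Y$.

In $Y$, the pants cap off to an annulus between $u_1$ and $u_2$, which induces the framings of the level tori. Hence $1/s$ and $-1/s$ surgery along $u_1$ and $u_2$, relative to these framings, returns $Y$. In the lens space, the same surgeries reglue the two levels by Dehn twists. They produce another lens space, in which the winding numbers become
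\[ (\alpha,\,k+\beta\pm\beta ns) \qquad\text{and}\qquad (l-\alpha\pm\alpha ns,\,-\beta). \]
Since $K$ still has a surgery to $Y$ for every $s$, the self-linking computation shows that the two signs agree. Choose the direction of twisting so that both are positive. Then $K$ has class $(l_s,k_s)$. The intersection number of $u_1$ and $u_2$ is still $\pm n$, so the new lens space has order $p_s$. This proves the first assertion.

Now suppose that $n\ge3$ and $\alpha,\beta\ge4$, and that $(p_s,k_s)$ is a Berge pair for arbitrarily large $s$. Apply Lemma \ref{l: crossings} to these pairs with $R=0$. It gives $|n-I|\le1$. The number $n$ is odd, since otherwise $\alpha,\beta,k,l$ would all be odd. Since $\gcd(k_s,l_s)=1$, the number $I$ is even, and the crossings have distinct non-zero heights. So $\delta=0$, and some crossing has $h\ge(n-1)/2\ge n/3$. By \eqref{e: height} and $\alpha k_s\equiv1\pmod{l_s}$, its position is $-\alpha h$. This crossing is good, so letting $s\to\infty$ gives
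\[ \frac{\alpha n}3\le\frac n2\Big(1+\frac\alpha\beta\Big). \]
That is, $2/3\le1/\alpha+1/\beta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: alexander}]
Put $T_\xi=\sum_{m>0}m\chi_{\xi+mp}$, so that $\chi_\xi=T_{\xi-p}-2T_\xi+T_{\xi+p}$. Let $E_\xi=T_\xi(K)-T_\xi(B)$ and $E(t)=\sum E_\xi t^\xi$. The stated identity follows from \eqref{e: chi}.

The knots $K$ and $B$ have the same function $A$, so $T_\xi(B)=\max(V_\xi-H_\xi,0)$, where $V_\xi$ and $H_\xi$ are those of $K$. By \eqref{e: V},
\[ E_\xi=\min(V_\xi,H_\xi)+\chi(\A_\xi^\red). \]
So \eqref{e: R} gives $\sum|E_\xi|\le R+V_{\xi_0}$. The quotient map $\A_\xi\to\A_{\xi+p}$ commutes with the maps $v$, and multiplication by $U$ factors through it. Hence $V_{\xi_0}\le V_{\xi_0+p}+1\le R+1$.
\end{proof}

\end{document}
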